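\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\title{Near-optimal spectral gaps for random gluings\\of pairs of pants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Glue hyperbolic pairs of pants with all cuffs of length $\ell$ along a
random cubic graph, using independent uniform twists. We show that, for
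each sufficiently large $\ell$, the first Laplace eigenvalue lies
between $1/4-C\ell e^{-\ell/4}$ and $1/4-ce^{-\ell/4}$ with probability
tending to one as the genus $g$ grows. The lower bound also holds when
$\ell$ grows up to $c\log\log g$, so the spectral gap then converges to
$1/4$. The graph need not be random or nearly Ramanujan: well-separated
short cycles and a two-sided spectral gap of order $1/\ell$ suffice, and
this order is optimal. We also show that the growth exponent of an
infinite tree of pants tends to one as $\ell\to\infty$, uniformly over
all twists, which confirms a conjecture of Mathien. The proof compares
the Laplacian with a non-backtracking operator acting on functions on
the cuffs.
\end{abstract}

\section{Introduction}\label{sec:intro}

Gluing copies of one pair of pants along a cubic graph is among the
oldest ways to produce closed hyperbolic surfaces of large genus with a
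uniform spectral gap. We show that long cuffs and random twists bring
this construction to the optimal value $1/4$, and we determine the
exponential rate in the cuff length.

Let $P$ be the hyperbolic pair of pants with three geodesic cuffs of
length $\ell$. Identify each cuff with $\T=\R/\ell\Z$, using the boundary
orientation and placing the origin at the foot of a seam. Let $G$ be a
cubic graph, with loops and multiple edges allowed. Take one copy of $P$
for each vertex and assign its cuffs to the three half-edges there. Write
$\bar e$ for the half-edge paired with $e$. Given twists
$\tau_e=\tau_{\bar e}\in\T$, identify the point $x$ of cuff $e$ with the
point $\tau_e-x$ of cuff $\bar e$. This gives an oriented hyperbolic
surface $X=X(G,\ell,\tau)$. If $G$ is connected with $N$ vertices, its
genus is $g=N/2+1$. We list its eigenvalues with multiplicity as
$0=\lambda_0\le\lambda_1\le\cdots$. The twists are called \emph{uniform}
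if they are independent and uniformly distributed, one for each edge.

\begin{theorem}[Spectral gap of a random gluing]\label{thm:main}
There are absolute constants $c,C,\ell_0>0$ with the following
properties. Let $G$ be sampled from the cubic configuration model on
$2g-2$ vertices, and let the twists be uniform and independent of $G$.
For every sequence $\ell=\ell(g)$ with $\ell_0\le\ell\le c\log\log g$,
\begin{equation}\label{intro:lower}
 \PP\bigl\{\lambda_1(X)\ge\tfrac14-C\ell e^{-\ell/4}\bigr\}
 \longrightarrow1\qquad(g\to\infty).
\end{equation}
For every fixed $\ell\ge\ell_0$, one also has
\begin{equation}\label{intro:upper}
 \PP\bigl\{\lambda_1(X)\le\tfrac14-ce^{-\ell/4}\bigr\}
 \longrightarrow1\qquad(g\to\infty).
\end{equation}
\end{theorem}

Any sequence of closed hyperbolic surfaces with genus tending to
infinity has $\limsup\lambda_1\le1/4$ \cite{Huber}. Hence
$\lambda_1(X)\to1/4$ in probability whenever $\ell\to\infty$ within the
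stated range. Another consequence is that every sufficiently large genus
contains a surface with $\lambda_1\ge1/4-\varepsilon$ and a pants
decomposition by curves of length $(4+o(1))\log(1/\varepsilon)$, where
$o(1)$ refers to $\varepsilon\to0$. We do not treat cuffs longer than
$c\log\log g$, and we do not know whether the factor $\ell$ in
\eqref{intro:lower} is needed.

The twists matter. If they are chosen so that $X$ is doubled along the
seams, the seams bisect $X$ and have total length $O(Ne^{-\ell/4})$.
Buser's inequality \cite{Buser82} then gives $\lambda_1=O(e^{-\ell/4})$
for every graph. On the infinite tree, by contrast, all twists are good.

\begin{theorem}[Trees of pants]\label{thm:tree}
Let $G$ be the infinite cubic tree and $\ell\ge\ell_0$. For every choice
of twists and every $o\in X$,
\[
 \inf\operatorname{Spec}\Delta_X\ge\tfrac14-C\ell e^{-\ell/4},\qquad
 \limsup_{R\to\infty}\frac{\log\operatorname{Area}B(o,R)}R
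 \ge1-C\ell e^{-\ell/4}.
\]
\end{theorem}

\subsection{Relation to earlier work}

Buser introduced the gluing along cubic graphs and obtained a uniform
positive gap from isoperimetry \cite{Buser78}. For a fixed graph and
$\ell\to0$, the small eigenvalues are asymptotically proportional to
$\ell$ times those of the graph Laplacian \cite{Burger}. Buser's
conjecture that some sequence of surfaces has $\lambda_1\to1/4$ was
proved by Hide and Magee, by a different construction \cite{HM}. The
optimal gap is now known for the new spectrum of random covers of a
closed surface \cite{MPvH}, and for Weil--Petersson random surfaces
\cite{AM,HMT}. Those results do not apply to the present model. Its twists
vary independently, whereas they would be periodic in a cover, and a
typical Weil--Petersson surface has no pants decomposition of total
length below $g^{7/6-\varepsilon}$ \cite{GPY}. To our knowledge, no bound
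approaching $1/4$ was known for it.

Budzinski, Curien and Petri used random gluings with long cuffs and zero
twists to find the minimal diameter in large genus \cite{BCP}. Mathien
extended their model to random lengths and twists \cite{Mathien}. For
fixed $\ell$ and independent twists of law $\nu$, he proved that the
diameter is $(\alpha^{-1}+o(1))\log g$. Here $\alpha=\alpha(\ell,\nu)\le1$
is the exponential growth rate of the number of pants meeting a ball in
the corresponding tree of pants. He showed that $\alpha\to1$ as
$\ell\to\infty$ when $\nu$ is uniform, and conjectured the same for many
other laws \cite[\S1.3]{Mathien}. Since each pair of pants has area $2\pi$,
Theorem~\ref{thm:tree} gives $\alpha\ge1-C\ell e^{-\ell/4}$ for every
$\nu$. Long-cuff gluings have also been used to construct surfaces with
large systole \cite{Petri,Cai}.

Our probabilistic argument builds on the non-backtracking proofs of
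Friedman's theorem \cite{Friedman,Bordenave}. Operator-valued
non-backtracking weights were used by Bordenave and Collins \cite{BC}, and
scalar weights with nonzero mean by Stephan and Massouli\'e \cite{SM}.
Deforming a parameter in the Ihara--Bass formula to control a quadratic
form appears in \cite{FM}. Taking moments on a deterministic graph that
is tangle-free at scale $(\log\log N)^2$ is the method of Mohanty,
O'Donnell and Paredes for random signs \cite{MOP}. The additional
ingredients here are a boundary comparison that survives the
degeneration of $P$ as $\ell\to\infty$, and a treatment of the nonzero
mean of a random twist.

\subsection{An estimate for a fixed graph}

For a finite cubic graph let $3=\theta_1\ge\theta_2\ge\dots\ge\theta_N$ be
the adjacency eigenvalues, and put $\theta_*=\max_{i\ge2}|\theta_i|$. For
an integer $r$, a graph is \emph{$r$-tangle-free} if each ball of radius
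$r$ contains at most one cycle. Loops and double edges count as cycles.

\begin{theorem}[Random twists on a fixed graph]\label{thm:finite}
There are absolute constants $C_0,\ell_0$ such that the following holds
for $\ell\ge\ell_0$. Let $G$ be an $r$-tangle-free cubic graph on
$N\ge16$ vertices with
\begin{equation}\label{intro:hyp}
 \theta_*\le3-C_0/\ell,\qquad r\ge e^{C_0\ell}(\log\log N)^2.
\end{equation}
For uniform twists, with probability at least $1-N^{-1/2}$,
\[
 \lambda_1(X)\ge\tfrac14-C_0\ell e^{-\ell/4}.
\]
\end{theorem}

With probability tending to one, the configuration model has
$\theta_*\le2\sqrt2+o(1)$ and is
$\lfloor\frac15\log_2N\rfloor$-tangle-free \cite{Friedman,Bordenave}.
Theorem~\ref{thm:finite} therefore implies \eqref{intro:lower}.
Proposition~\ref{sharp:graph} shows that the scale $1/\ell$ in
\eqref{intro:hyp} cannot be lowered.

\subsection{Outline of the proof and conventions}

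The argument has three parts.

First, we restrict the Green kernel of the completed pair of pants to its
cuffs. Paths that return to their starting cuff around another cuff
contribute a reflected term. Deleting this term changes the energy by at
most $C\ell e^{-\ell/4}$ times the squared $H^1$ norm
(Section~\ref{sec:pants}).

Second, the modified energy satisfies an exact flux inequality. This
proves Theorem~\ref{thm:tree}. It also reduces Theorem~\ref{thm:finite} to
showing that a non-backtracking operator $K$ has at most one eigenvalue
greater than one (Section~\ref{sec:trees}).

Third, we bound the fluctuation of a power of $K$ by the moment method
(Section~\ref{sec:moments}). The mean of $K$ is governed by the
non-backtracking matrix of $G$, and its powers are close to rank one.
Section~\ref{sec:gap} combines these facts and proves the sharpness
statements, including \eqref{intro:upper}.

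All Hilbert spaces are real. The letters $c,C$ denote positive absolute
constants that may change from line to line, and $\ell_0$ is chosen after
all of them. For a symmetric operator $A$ we write
$A[\phi]=\ip{A\phi}\phi$.

\section{Boundary operators of a pair of pants with long cuffs}
\label{sec:pants}

When $\ell$ is large, distinct cuffs of $P$ come within distance about
$e^{-\ell/4}$ of each other. Unweighted boundary norms would lose powers
of this distance. We therefore use weights adapted to the local width of
$P$, and then normalize the result to obtain transmission operators
between the cuffs.

Throughout, $\lambda=s(1-s)$ with $1/2<s\le3/4$, and
\[
 Q_\lambda(u;\Omega)=\int_\Omega\bigl(|\nabla u|^2-\lambda u^2\bigr).
\]
Let $g_s(d)>0$ be the kernel of $(\Delta-\lambda)^{-1}$ on $\mathbb H$ at
distance $d$. Uniformly in $s$, it is $O(1+|\log d|)$ for $d\le1$ and
comparable to $e^{-sd}$ for $d\ge1$. Its derivatives of any fixed order
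are $O(e^{-sd})$ for $d\ge1$.

\subsection{Geometry and Green kernels}

Each cuff contains two antipodal seam feet. For $x\in\partial P$, let
$a(x)\in[0,\ell/4]$ be $\ell/4$ minus the distance along the cuff from $x$
to the nearer foot. Let $Y=\pi_1(P)\backslash\mathbb H$ be $P$ with three
funnels attached, and put
\[
 G_Y(z,z')=\sum_{\gamma\in\pi_1(P)}g_s(d(\tilde z,\gamma\tilde z')).
\]
If $x,y$ lie on the same cuff, lift them to the same boundary line of
$\widetilde P$. Let $U(x,y)$ be the part of this sum over elements that do
not stabilize that line. Set $U(x,y)=0$ for points on different cuffs.

\begin{lemma}[Collars and kernel bounds]\label{pants:geometry}
The normal segments of length $ce^{-a(x)}$ issuing from the points
$x\in\partial P$ are embedded in $P$ and pairwise disjoint. The spectrum
of $Y$ is contained in $[1/4,\infty)$, and
\begin{gather}
 \sup_{z\in P}\int_PG_Y(z,z')\,dz'\le C,\label{pants:schur}\\
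 |\partial_x^j\partial_y^kU(x,y)|\le Ce^{-\ell/4}e^{-sa(x)}e^{-sa(y)}
 \qquad(0\le j,k\le2).\label{pants:U}
\end{gather}
\end{lemma}

\begin{proof}
The seams cut $P$ into two right-angled hexagons whose sides have
alternating lengths $\ell/2$ and $w$. Each hexagon consists of six
Lambert quadrilaterals with angle $\pi/3$ at its centre. The formulas for
these quadrilaterals \cite[Theorem~2.3.1]{BuserBook} give
\begin{equation}\label{pants:seam}
 \sinh(w/2)\sinh(\ell/4)=1/2,\qquad w\asymp e^{-\ell/4}.
\end{equation}
They also show that the centre is at distance $O(1)$ from the midpoints
of the long sides, and at distance $\ell/4+O(1)$ from the midpoints of
the seams.

Join the centres of adjacent hexagons in $\widetilde P$. This gives a
cubic tree $\mathcal T$ whose edges have length $\ell/2+O(1)$ and meet at
angles $2\pi/3$. Each hexagon lies within $O(1)$ of its part of
$\mathcal T$. A reduced path in $\mathcal T$ through $j$ vertices is a
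broken geodesic, and the distance between its endpoints is at least its
length minus $Cj$.

There are at most $3\cdot2^j$ hexagons at combinatorial distance $j$ from
a given one, and they are at distance at least $(j-1)\ell/2-C(j+1)$ from
it. The integral of $g_s(d(z,\cdot))$ over a hexagon at distance $d$ from
$z$ is $O(e^{-sd})$, since the hexagon has area $\pi$. Summing proves
\eqref{pants:schur}. The same count shows that the Poincar\'e series of
$\pi_1(P)$ converges at exponent $1/2$. By \cite{Patterson}, the spectrum
of $Y$ lies in $[1/4,\infty)$.

The hexagons touching a boundary line form an infinite path in
$\mathcal T$. A lift of $x$ on that line is within $O(1)$ of a point of
this path, and that point is at distance at least $a(x)-O(1)$ from both
ends of its edge. Every hexagon touches exactly one lift of each cuff.
Thus distinct lifts of one cuff give paths with no common vertex. For each
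term of $U(x,y)$, the two associated points of $\mathcal T$ are therefore
separated by $j\ge1$ full edges, and
\[
 d(\tilde x,\gamma\tilde y)\ge a(x)+a(y)+j\ell/2-Cj.
\]
At most $C2^j$ terms have a given $j$. Summation proves \eqref{pants:U}.

Finally, consider the distance $d$ from $\tilde x$ to another boundary
line. If the two lines touch no common hexagon, then $d\ge1$. Otherwise a
seam is their common perpendicular, and $\sinh d=\sinh w\cosh t$, where
$t\ge\ell/4-a(x)$ is the distance from $\tilde x$ to its foot. In both
cases $d\ge ce^{-a(x)}$. Normals to one line never meet, so the first
assertion follows after decreasing $c$.
\end{proof}

\subsection{Removing the reflected term}

Let $F$ be the funnel with boundary $\T$. Its double is a hyperbolic
cylinder, so even reflection gives
$\int_F|\nabla u|^2\ge\frac14\int_Fu^2$ on $H^1(F)$. Define the
Dirichlet-to-Neumann operators $D,\Lambda:H^{1/2}\to H^{-1/2}$, on $\T$ and
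$\partial P$ respectively, by
\[
 D[\phi]=\min_{u|_{\partial F}=\phi}Q_\lambda(u;F),\qquad
 \Lambda[\phi]=\min_{u|_{\partial P}=\phi}Q_\lambda(u;P).
\]
We add a subscript $\lambda$ when needed, and let $D$ act on $\partial P$
one cuff at a time. The operator $D$ is positive and invertible,
decreases as $\lambda$ increases, and commutes with all isometries of
$\T$. Put $A=\Lambda+D$. Then $A[\phi]$ is the least value of
$Q_\lambda(u;Y)$ among functions with trace $\phi$ on $\partial P$.

The Euler--Lagrange equation shows that $A^{-1}$ is the integral operator
with kernel $G_Y$ on $\partial P$. In the same way, $(2D)^{-1}$ has kernel
$\sum_{k\in\Z}g_s(|x-y+k\ell|)$. Hence
\begin{equation}\label{pants:diagonal}
 \text{each diagonal block of }A^{-1}-U\text{ equals }(2D)^{-1}.
\end{equation}
Moreover $D\one=d_0\one$, where $d_0=(2\int_\R g_s(|t|)\,dt)^{-1}\ge c$.
We use two norms for functions on $\partial P$:
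\[
 |\phi|_P=\min_{u|_{\partial P}=\phi}\|u\|_{H^1(P)},\qquad
 \|\psi\|_*=\max_{0\le j\le2}\sup_xe^{sa(x)}|\psi^{(j)}(x)|.
\]

\begin{lemma}[Weighted boundary estimates]\label{pants:weighted}
For $\phi,\phi'\in H^{1/2}(\partial P)$ and $\psi\in C^2(\partial P)$,
\begin{align}
 |\phi|_P^2&\le CA[\phi],&
 |\ip{\Lambda\phi}{\phi'}|&\le C|\phi|_P|\phi'|_P,\label{pants:coercive}\\
 |\psi|_P&\le C\sqrt\ell\,\|\psi\|_*,&
 |\ip{A\phi}\psi|&\le C\sqrt\ell\,|\phi|_P\|\psi\|_*.\label{pants:pairing}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{pants:schur} and Schur's test, the compression of
$(\Delta_Y-\lambda)^{-1}$ to $L^2(P)$ has norm at most $C$. Equivalently,
$\int_Pu^2\le CQ_\lambda(u;Y)$ on $H^1(Y)$. The funnels contribute
nonnegatively to $Q_\lambda$, so
\[
 \|u\|_{H^1(P)}^2\le CQ_\lambda(u;Y).
\]
This proves the first inequality. It also shows that $Q_\lambda$ is
uniformly coercive on $H^1_0(P)$. The minimizer defining $\Lambda[\phi]$
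thus has $H^1$ norm at most $C|\phi|_P$, which gives the second.

Use Fermi coordinates $(x,t)$ on the collars of
Lemma~\ref{pants:geometry}. The extension $\psi(x)(1-te^{a(x)}/c)_+$ has
squared $H^1$ norm at most
\[
 C\int_{\partial P}\bigl(e^a\psi^2+e^{-a}\psi'^2\bigr)
 \le C\ell\|\psi\|_*^2,
\]
because $2s\ge1$. The one-dimensional trace inequality on each normal
segment gives
\begin{equation}\label{pants:trace}
 \int_{\partial P}e^{-a}\phi^2\le C|\phi|_P^2.
\end{equation}

It remains to estimate $D\psi$ on one cuff. Let $v$ be the minimizing
extension of $\psi$ to $F$. In the double of $F$, take the two points
outside $F$ at normal distance one from the zeros of $a$. Let $h$ be the
sum of the cylinder Green functions with these poles. It is a positive
$H^1$ solution of $\Delta h=\lambda h$ on $F$, and
$h(x,t)\asymp e^{-sa(x)}$ for $0\le t\le2$. The maximum principle, valid
because $Q_\lambda$ is coercive on $F$, gives $|v|\le C\|\psi\|_*h$. The
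boundary gradient estimate on unit half-balls then gives
$|D\psi|\le Ce^{-sa}\|\psi\|_*$. By Cauchy--Schwarz and
\eqref{pants:trace},
\[
 |\ip\phi{D\psi}|\le C\sqrt\ell\,|\phi|_P\|\psi\|_*.
\]
Adding the bound for $\ip{\Lambda\phi}\psi$ completes the proof.
\end{proof}

\begin{proposition}[Comparison of energies]\label{pants:comparison}
There is an absolute $C_1\ge1$ with the following property. Put
$\delta=C_1\ell e^{-\ell/4}$. The operator $A^{-1}-U$ has an inverse
$A^\circ\ge A/2$, and $\Lambda^\circ=A^\circ-D$ satisfies
\begin{equation}\label{pants:error}
 |\ip{(\Lambda^\circ-\Lambda)\phi}{\phi'}|\le\delta|\phi|_P|\phi'|_P.
\end{equation}
\end{proposition}

\begin{proof}
We have $(UA\phi)(x)=\ip{A\phi}{U(x,\cdot)}$. Differentiate this up to two
times and apply \eqref{pants:U} and \eqref{pants:pairing}. The result is
$\|UA\phi\|_*\le C\sqrt\ell e^{-\ell/4}|\phi|_P$. Another use of
\eqref{pants:pairing} gives
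\[
 |UA\phi|_P\le C\ell e^{-\ell/4}|\phi|_P,\qquad
 |\ip{AUA\phi}{\phi'}|\le C\ell e^{-\ell/4}|\phi|_P|\phi'|_P.
\]
Thus $1-UA$ has an inverse of norm at most two for $|\cdot|_P$. Since
$A^{-1}-U=(1-UA)A^{-1}$, we obtain $A^\circ=A+AUA(1-UA)^{-1}$. This proves
\eqref{pants:error}, and \eqref{pants:coercive} then gives
$A^\circ\ge A/2$.
\end{proof}

In particular, every $u\in H^1(P)$ with trace $\phi$ satisfies
\begin{equation}\label{pants:upper}
 \Lambda^\circ[\phi]\le Q_\lambda(u;P)+\delta\|u\|_{H^1(P)}^2.
\end{equation}

\subsection{Transmission operators}

Define a symmetric operator $S$ on $L^2(\T)^3$ by
\[
 1+S=(2D)^{1/2}(A^{-1}-U)(2D)^{1/2}.
\]
Then $1+S$ is positive and invertible. By \eqref{pants:diagonal}, the
diagonal blocks of $S$ vanish. Denote its other blocks by
$T_{ij}=T_{ji}^*$. With $f=(2D)^{1/2}\phi$,
\begin{equation}\label{pants:normalized}
 \Lambda^\circ[\phi]=\ip{(1+S)^{-1}f}f-\tfrac12\|f\|^2.
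\end{equation}
Let $\Pi$ be the orthogonal projection of $L^2(\T)$ onto the constants.

\begin{lemma}[Flux and mean transmission]\label{pants:flux}
For any numbering of the cuffs,
\begin{equation}\label{pants:fluxineq}
 \Lambda^\circ[\phi]\ge D[\phi_1]-D[\phi_2]-D[\phi_3],
\end{equation}
with equality when $f_2=T_{21}f_1$ and $f_3=T_{31}f_1$. Moreover
\begin{equation}\label{pants:mu}
 \Pi T_{ij}\Pi=\tfrac\mu2\Pi\quad(i\ne j),\qquad 0<\mu\le1+C/\ell.
\end{equation}
\end{lemma}

\begin{proof}
Put $h=(f_1,0,0)$. Then $\ip fh=\|f_1\|^2=\ip{(1+S)h}h$. Cauchy--Schwarz
gives $\ip{(1+S)^{-1}f}f\ge\|f_1\|^2$, with equality for $f=(1+S)h$. This
proves the first assertion.

The number $\mu$ is independent of $i,j$ by the symmetry of $P$, and is
positive because $G_Y>0$. Write $\phi=t\one+\psi$ with
$\int_{\partial P}\psi=0$. Then $\ip{D\one}\psi=0$ and
$|\one|_P^2\le2\pi$. Equations \eqref{pants:coercive} and
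\eqref{pants:error} imply
\[
 A^\circ[\phi]\ge t^2(3\ell d_0-C)-C|t||\psi|_P+c|\psi|_P^2
 \ge t^2(3\ell d_0-C').
\]
Consequently
\[
 3\ell(1+\mu)=\ip{(1+S)\one}\one
 =2d_0\sup_{\phi\ne0}\frac{\ip\one\phi^2}{A^\circ[\phi]}
 \le\frac{18\ell^2d_0}{3\ell d_0-C'}.
\]
Since $d_0\ge c$, this gives \eqref{pants:mu}.
\end{proof}

The remaining bounds may lose a factor $e^{C\ell}$. They affect only the
tangle-free radius required in \eqref{intro:hyp}.

\begin{lemma}[Coarse bounds]\label{pants:coarse}
For $\lambda=1/4-5\delta$,
\[
 e^{-C\ell}|\phi|_P^2\le D[\phi]\le e^{C\ell}|\phi|_P^2,\qquad
 \|T_{ij}\|\le1-e^{-C\ell},\qquad\|T_{ij}\|_{\HS}\le e^{C\ell}.
\]
\end{lemma}

\begin{proof}
On a funnel, $4\delta\|u\|_{H^1}^2\le Q_\lambda(u;F)\le\|u\|_{H^1}^2$.
Reflection across the cuffs, followed by a cutoff at distance
$ce^{-\ell/4}$, transfers functions between $P$ and the funnels. It
multiplies $H^1$ norms by at most $e^{C\ell}$, which proves the first
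assertion. Together with \eqref{pants:coercive} and \eqref{pants:error},
this gives $A^\circ\le e^{C\ell}D$, or $1+S\ge e^{-C\ell}$. Restricting to
two cuffs gives the bound for $\|T_{ij}\|$.

Testing with $e^{i\omega x}(1-(1+|\omega|)t)_+$ shows that the Fourier
multiplier of $D$ at frequency $\omega$ is at most $C(1+|\omega|)$. Hence
$\|T_{ij}\|_{\HS}$ is at most a constant times the $H^1(\T^2)$ norm of
$G_Y$ on the product of the two cuffs. These cuffs are at distance at
least $ce^{-\ell/4}$. The count in Lemma~\ref{pants:geometry} therefore
bounds this kernel and its first derivatives by $e^{C\ell}$.
\end{proof}

\section{Trees of pants and the non-backtracking operator}
\label{sec:trees}

The flux inequality telescopes on a tree. We use it once to bound the
spectrum, and again at two nearby values of $\lambda$ to obtain decay of
products of transmission operators. We then pass to finite graphs.

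\subsection{Decay along a tree}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Orient the tree away from one end, so that each pair of pants has one
incoming and two outgoing cuffs. For $u\in C_c^\infty(X)$, sum
\eqref{pants:upper} and \eqref{pants:fluxineq} over all pants. The terms
involving $D$ cancel, because $D$ commutes with the gluing maps. Thus
$Q_\lambda(u;X)+\delta\|u\|_{H^1(X)}^2\ge0$. Letting $\lambda\uparrow1/4$
gives $\inf\operatorname{Spec}\Delta_X\ge1/4-2\delta$. Brooks' inequality
\cite{Brooks} bounds the bottom of the spectrum by one quarter of the
square of the upper growth exponent. That exponent is therefore at least
$\sqrt{1-8\delta}$.
\end{proof}

From now on fix $\lambda=1/4-5\delta$. Regard a half-edge $e$ as a directed
edge leaving its vertex. Write $e\to e'$ if $e'$ and $\bar e$ are distinct
half-edges at the same vertex, and write $T_{\bar ee'}$ for the
corresponding block of $S$. A \emph{walk} always means a
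non-backtracking sequence $e_1\to\dots\to e_m$. Put
$(J_e\phi)(x)=\phi(\tau_e-x)$. This is a symmetric unitary operator, and
its average over a uniform twist is $\Pi$.

For a walk $p=(e_1,\dots,e_m)$ set
\[
 \wt(p)=\|T_{\bar e_1e_2}R_2T_{\bar e_2e_3}\cdots
 R_{m-1}T_{\bar e_{m-1}e_m}\|,\qquad R_i\in\{J_{e_i},\Pi\},
\]
with $\wt(p)=1$ when $m=1$. The set of positions at which $\Pi$ is chosen
is the \emph{pattern}. Reversing the walk and its pattern replaces the
product by its adjoint, and so preserves the weight.

\begin{proposition}[Square summability]\label{tree:decay}
There is an integer $L$ with $\ell\le L\le e^{C\ell}$ such that
$\|T_{ij}\|\le e^{-1/L}$, $\|T_{ij}\|_{\HS}\le L$, and
\begin{equation}\label{tree:sum}
 \sum_{p=(e_1,\dots,e_m)}\wt(p)^2\le Le^{-m/L}.
\end{equation}
Here the cubic graph, the twists, the first edge $e_1$, the length $m$
and the pattern are arbitrary but fixed.
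\end{proposition}

\begin{proof}
By passing to the universal cover, we may assume that the graph is a
tree. Choosing $R_i=\Pi$ then amounts to averaging the twists at depth
$i$. By convexity it suffices to treat $R_i=J_{e_i}$ for all $i$.

Given $\sigma\in L^2(\T)$, put $f_{\bar e_1}=\sigma$. Along each step
$e\to e'$ of a walk starting with $e_1$, define
\[
 f_{e'}=T_{e'\bar e}f_{\bar e},\qquad f_{\bar e'}=J_{e'}f_{e'}.
\]
Let $E_i$ be the sum of $\|f_{\bar e_i}\|^2$ over the walks of length $i$.
Let $\Omega$ be the union of the pants entered by walks of length at most
$m$. The boundary values $\phi=(2D_\lambda)^{-1/2}f$ agree across the cuffs.
Extend them to a function $u$ on $\Omega$ by minimizing $Q_\lambda$ on
each pair of pants.

Write $\mathcal N=\|u\|_{H^1(\Omega)}^2$. Let $I=E_1/2$ and $O=E_{m+1}/2$
be the $D_\lambda$-energies on the incoming and outgoing boundary of
$\Omega$. The equality case of \eqref{pants:fluxineq}, with
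\eqref{pants:error}, gives
\[
 Q_\lambda(u;\Omega)-\delta\mathcal N\le I-O.
\]
Now apply \eqref{pants:upper} and \eqref{pants:fluxineq} at
$\lambda'=\lambda+4\delta<1/4$. Since $0\le D_{\lambda'}\le D_\lambda$,
\[
 Q_\lambda(u;\Omega)-4\delta\|u\|_2^2+\delta\mathcal N\ge-O.
\]
Together these give $4\delta\|u\|_2^2\le I+2\delta\mathcal N$. The first
also gives $\mathcal N\le I+\delta\mathcal N+\frac54\|u\|_2^2$. Hence
$\mathcal N\le2I/\delta$, independently of $m$. Lemma~\ref{pants:coarse}
yields $\sum_{i\ge1}E_i\le L_1E_1$ with $L_1=e^{C\ell}$.

Apply this bound to every subtree at depth $m$ to get
$\sum_{i\ge m}E_i\le L_1E_m$. Successive tail sums thus have ratio at most
$1-1/L_1$, and
\[
 E_m\le L_1(1-1/L_1)^{m-1}\|\sigma\|^2.
\]
Use this last estimate with first edge $e_2$ and
$\sigma=J_{e_2}T_{e_2\bar e_1}\zeta$, and sum over an orthonormal basis of
vectors $\zeta$. For $m\ge2$, the left side of \eqref{tree:sum} is then at
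most $2L_1(1-1/L_1)^{m-2}\max\|T_{ij}\|_{\HS}^2$. The proposition follows
from Lemma~\ref{pants:coarse} on choosing $L$ large enough.
\end{proof}

\subsection{Reduction of the spectral gap}

Let $G$ be finite and $\mathcal H=\bigoplus_eL^2(\T)$, with one summand for
each half-edge. Let $S$ act at every vertex, put $(Jf)_e=J_ef_{\bar e}$,
and define $K=JS$. The nonzero blocks of $K$ and of $\overline K=\E K$ are
\[
 K_{ee'}=J_eT_{\bar ee'},\qquad
 \overline K_{ee'}=\Pi T_{\bar ee'}\qquad(e\to e').
\]
Both operators have norm at most two.

\begin{proposition}[Detection of a small eigenvalue]\label{tree:reduction}
If $\lambda_1(X)<1/4-7\delta$, then $K$ has two linearly independent
eigenvectors with eigenvalues in $(1,\infty)$.
\end{proposition}

\begin{proof}
For $0\le z\le1$, let $M_z$ be the compression of $(1+zS)^{-1}-\frac12$ to
$\ker(J-1)$. This family is norm continuous, $M_0=\frac12$, and
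$M_z-\frac12$ is compact.

Every nonzero $u$ in the span of the first two eigenfunctions satisfies
$Q_\lambda(u;X)+\delta\|u\|_{H^1}^2<0$, since $\lambda_1<\lambda-2\delta$.
Let $\phi$ be its trace on the cuffs. Then $f=(2D)^{1/2}\phi$ lies in
$\ker(J-1)$, and \eqref{pants:upper} and \eqref{pants:normalized} give
$M_1[f]<0$. In particular $f\ne0$, so $M_1$ has at least two negative
eigenvalues. The two lowest min--max values of $M_z$ must each vanish
somewhere in $(0,1)$. Hence $\sum_{0<z<1}\dim\ker M_z\ge2$.

For $f\in\ker M_z$ put $h=(1+zS)^{-1}f$. Then $(1+zS)h$ lies in
$\ker(J-1)$, while $(1-zS)h=2h-f$ lies in $\ker(J+1)$. That is,
\[
 J(h+zSh)=h+zSh,\qquad J(h-zSh)=-h+zSh.
\]
Subtracting gives $Kh=z^{-1}h$. The map $f\mapsto h$ is injective, and the
proposition follows.
\end{proof}

\section{Moment estimates on a tangle-free graph}\label{sec:moments}

A uniform twist has mean $\Pi$, so an edge used only once in a trace does
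not make the expectation vanish. We centre blocks of $b$ consecutive
steps instead. Long runs of such edges then disappear, and by
\eqref{pants:mu} a short run costs only $e^{Cb/\ell}$.

\subsection{Short cycles and excess}

\begin{lemma}[Tangle-free graphs]\label{mom:graphs}
Let $H$ be a connected $r$-tangle-free graph with $v$ vertices and
degrees at most three, where $r\ge20$.
\begin{enumerate}
\item At most two walks of a given length at most $r$ join two given
vertices.
\item The number of edges is at most $v+1+Cv\log(2v)/r$.
\item If $H$ is cubic, then $v\ge2^{r-1}$, and $H$ has at most
$Cv2^{-r/4}$ cycles of length at most $r/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The walks in (1) lie in a graph with at most one cycle. Given its
endpoints and length, such a walk is determined by its direction around
that cycle.

Call a cycle short if its length is at most $r/2$. Distinct short cycles
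are more than $r/2$ apart, so there are at most $1+4v/r$ of them. Delete
one edge from each. The remaining graph has girth greater than $r/2$. If
it has $v+x$ edges with $x>0$, the irregular Moore bound \cite{AHL} gives
$v\ge(1+2x/v)^{r/4-1}$. Since $2x\le v$, this proves (2).

In a cubic graph, (1) shows that a ball of radius $j\le r$ has at least
$2^{j-1}$ vertices. Balls of radius $\lfloor r/4\rfloor$ centred on
distinct short cycles are disjoint. This proves (3).
\end{proof}

\subsection{Powers of the centred operator}

For the rest of this section, $G$ is a connected $r$-tangle-free cubic
graph on $N\ge16$ vertices, $r\ge20$, and the twists are uniform. Fix an
integer $b\ge1$ and set
\[
 Z=K^b-\overline K^{\,b},\qquad q=\lceil\log N\rceil,\qquad
 \rho=e^{-1/(2L)}.
\]

\begin{proposition}[Centred powers]\label{mom:trace}
Let $j\ge1$ and $n=jb$, and suppose that $r\ge Cn\log(qn)$. With
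probability at least $1-N^{-2}$,
\[
 \|Z^j\|\le(Lqn)^Ce^{Cb/\ell}(2\rho^b)^j.
\]
\end{proposition}

\begin{proof}
\emph{Expansion.} A block entry of $Z^j$ is a sum over walks
$(e_0,\dots,e_n)$. Each summand is a product of $j$ differences
\begin{equation}\label{mom:block}
 K_{e_ie_{i+1}}\cdots K_{e_{i+b-1}e_{i+b}}
 -\overline K_{e_ie_{i+1}}\cdots\overline K_{e_{i+b-1}e_{i+b}},
 \qquad i=0,b,\dots,n-b.
\end{equation}
Thus $\Tr(Z^jZ^{j*})^q$ is a sum over cyclic lists of $2q$ such walks, in
which consecutive walks share alternately their last and their first
edge. Call an undirected edge \emph{single} if it occurs exactly once in
the list. The first and last edges of a walk are never single.

If $e_i,\dots,e_{i+b-1}$ are all single, then \eqref{mom:block} has mean
zero and is independent of all the other factors. We may therefore
discard every list in which some walk has $2b$ consecutive single edges.
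In the other lists, expand all the differences. This gives $2^{2qj}$
patterns of factors $J_e$ and $\Pi$. Averaging the twists of the single
edges replaces their factors by $\Pi$. We bound the resulting sum
uniformly in the twists that remain.

\emph{Shapes.} Let $H$ be the union of the walks in a list. It is
connected and $r$-tangle-free, with at most $2q(n+1)$ edges. By
Lemma~\ref{mom:graphs} and the hypothesis on $r$, its number of edges
exceeds its number of vertices by at most $q$.

Mark both endpoints of the first and last edge of every walk. These are
at most $4q$ vertices, and they include all leaves of $H$. Counting
degrees shows that there are at most $6q$ vertices of degree three; mark
them too. The marked vertices cut $H$ into at most $15q$ paths, which we
call \emph{segments}. Each walk is a concatenation of whole segments. A
segment is either traversed once, in which case its length is less than
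$2b$, or traversed at least twice.

The \emph{shape} of the list is the isomorphism class of $H$ together with
its walks. To specify $H$, give a graph on at most $10q$ vertices with at
most $15q$ edges, and a length at most $n+1$ for each edge. By
Lemma~\ref{mom:graphs}, each walk is then specified by its endpoints and
one binary choice. There are therefore at most $(qn)^{Cq}$ shapes.

\emph{Embeddings.} Fix a shape and a pattern, and sum over the embeddings
of $H$ in $G$. The trace contains $2qn$ transmission operators. At least
two of them are located at marked vertices. Bound two such factors by
their Hilbert--Schmidt norms, which are at most $L$, and use operator
norms for the rest of the product.

For each segment traversed once, keep the product along that traversal.
If it has $m$ edges, this product is $(\mu/2)^{m-1}\Pi$ by
\eqref{pants:mu}. For each other segment, keep two traversals, which
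contribute a product of two weights. Bound every remaining transmission
operator by $\rho$, and every remaining $J_e$ or $\Pi$ by one.

Choose the image of one marked vertex in $N$ ways. Order and orient the
segments so that each begins at a vertex already placed. Sum over all
walks of the required length from that vertex, ignoring the other
constraints on an embedding. A segment of length $m$ traversed once
contributes at most
\[
 3\cdot2^{m-1}(\mu/2)^{m-1}\le3e^{Cb/\ell}\rho^{m-1},
\]
since $m<2b$ and $L\ge\ell$. By Cauchy--Schwarz and \eqref{tree:sum}, any
other segment contributes at most $3Le^{-m/L}\le3L\rho^{2(m-1)}$. In both
cases the exponent of $\rho$ is the number of transmission operators
kept. Multiplying, and summing over shapes and patterns, we obtain
\[
 \E\|Z^j\|^{2q}\le\E\Tr(Z^jZ^{j*})^q
 \le N\bigl[2^j(Lqn)^Ce^{Cb/\ell}\rho^n\bigr]^{2q}.
\]
Markov's inequality completes the proof, because $q\ge\log N$.
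\end{proof}

\subsection{The constant vector}

Let $\xi\in\mathcal H$ be the positive constant unit vector, and put
$\eta=\overline K^{\,*}\xi$. Then $\overline K\xi=\mu\xi$,
$\ip\eta\xi=\mu$, and $\|\eta_e\|\le2(3N)^{-1/2}$ for every $e$.

\begin{lemma}[Concentration]\label{mom:constant}
For $1\le n\le r/2$, with probability at least $1-C^nN^{-3/4}$,
\[
 |\ip\eta{K^n\xi}-\mu^{n+1}|\le N^{-1/8}+C^n2^{-r/4}.
\]
\end{lemma}

\begin{proof}
Write $\ip\eta{K^n\xi}=\sum_e\ip{\eta_e}{(K^n\xi)_e}$. Each summand is at
most $2^{n+1}/(3N)$ in absolute value, and depends only on twists within
distance $n$ of $e$. The variance of the sum is thus at most $C^n/N$.

If no walk of $n$ edges starting with $e$ repeats an undirected edge,
then $\E(K^n\xi)_e=\mu^n\xi_e$. Otherwise $e$ is within distance $n$ of a
cycle of length at most $n$. By Lemma~\ref{mom:graphs}, there are at most
$C^nN2^{-r/4}$ such half-edges. The mean therefore differs from
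$\mu^{n+1}$ by at most $C^n2^{-r/4}$. Now apply Chebyshev's inequality.
\end{proof}

\section{The spectral gap and its sharpness}\label{sec:gap}

We now write a power of $K$ as a rank-one operator plus an operator of
spectral radius less than one. Its eigenvalues above one then solve a
scalar equation with at most one solution. We end with the two upper
bounds announced in the introduction.

\subsection{Proof of the fixed-graph estimate}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Take $b=\lceil L^2\log\log N\rceil$. For $C_0$ large, \eqref{intro:hyp} gives
$r\ge L^5(\log\log N)^2$. Also $N\ge2^{r-1}$. For any given absolute $C$
and sufficiently large $\ell_0$, it follows that
\begin{equation}\label{gap:parameters}
 r\ge CbL\log(qbL),\qquad(L^2qb)^C\le e^{b/\ell},\qquad
 C^{bL}\le2^{r/100}.
\end{equation}
With probability at least $1-N^{-1/2}$, the conclusions of
Proposition~\ref{mom:trace} and Lemma~\ref{mom:constant} therefore hold for
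all $n=jb$ with $1\le j\le L$. We work on this event.

\emph{The mean operator.} Let $B_{ee'}=\one_{\{e\to e'\}}$ be the
non-backtracking matrix of $G$, so $\|B\|=2$. We recall its decomposition
\cite[Proposition~3.1]{LP}, which is unchanged for multigraphs. Take an
orthonormal basis of adjacency eigenfunctions. Pulling one of them, with
eigenvalue $\theta$, back to the two ends of each directed edge spans an
invariant subspace of dimension at most two. On it $B^2-\theta B+2=0$.
These subspaces are mutually orthogonal, and on their orthogonal
complement $B$ is minus the edge reversal.

Put $\kappa=C_0/\ell\le1/8$. If $|\theta|\le3-\kappa$, both roots of
$\beta^2-\theta\beta+2$ have modulus at most $2-\kappa$. Triangularizing
each block shows that $B^m$ has norm at most $Cm(2-\kappa)^m$ on the
orthogonal complement of the constants. By \eqref{pants:mu},
$\overline K^{\,b}=(\frac\mu2B\otimes\Pi)^{b-1}\overline K$. Hence
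\[
 \overline K^{\,b}=\mu^{b-1}\xi\eta^*+E,\qquad
 \|E\|\le Cb\bigl(\mu(1-\kappa/2)\bigr)^{b-1}.
\]

\emph{The remainder.} Put $V=Z+E=K^b-\mu^{b-1}\xi\eta^*$. By
\eqref{gap:parameters} there is an absolute $C_2$, independent of $C_0$,
such that with $\Xi=e^{C_2b/\ell}$,
\[
 \|Z^j\|\le\Xi(2\rho^b)^j\quad(1\le j\le L),\qquad
 \|E\|\le\Xi e^{-C_0b/(2\ell)}.
\]
Choose $C_0\ge4C_2+2$, so that $\Xi\|E\|\le2\rho^b$. A word in $Z$ and $E$
with $i$ letters $E$ has at most $i+1$ maximal runs of $Z$. Expanding $V^j$
into $2^j$ words gives
\[
 \|V^j\|\le\Xi(4\rho^b)^j\le e^{b/12}e^{-jb/(3L)}\qquad(0\le j\le L).
\]
In particular $\|V^L\|\le e^{-b/4}$, and therefore
\begin{equation}\label{gap:powers}
 \|V^m\|\le e^{b/12}e^{-mb/(4L)}\qquad(m\ge0).
\end{equation}

\emph{The scalar equation.} Suppose that $K^bv=\zeta v$ with $v\ne0$ and
$\zeta\ge1$. Then $(\zeta-V)v=\mu^{b-1}\ip\eta v\xi$, and $\zeta-V$ is
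invertible by \eqref{gap:powers}. So $\ip\eta v\ne0$, the vector $v$ is a
multiple of $(\zeta-V)^{-1}\xi$, and
\begin{equation}\label{gap:scalar}
 \zeta=\sum_{m\ge0}c_m\zeta^{-m},\qquad c_m=\mu^{b-1}\ip\eta{V^m\xi}.
\end{equation}
For $m>L$, \eqref{pants:mu} and \eqref{gap:powers} give
$|c_m|\le2e^{-mb/(8L)}$.

For $1\le m\le L$, use $V\xi=(K^b-\mu^b)\xi$. Expanding the other $m-1$
factors writes $\eta^*V^{m-1}$ as a combination of the functionals
$\eta^*K^{ib}$ with $i<m$. The absolute values of its coefficients sum to
at most $C^{bL}$. By Lemma~\ref{mom:constant} and \eqref{gap:parameters},
\[
 |c_m|\le C^{bL}\max_{0\le i<L}
 \bigl|\ip\eta{K^{(i+1)b}\xi}-\mu^b\ip\eta{K^{ib}\xi}\bigr|\le2^{-r/10}.
\]
Since $b\ge L^2$ and $r\ge L^5$, these bounds give $\sum_{m\ge1}m|c_m|<1$.
The right side of \eqref{gap:scalar} thus has Lipschitz constant less than
one on $[1,\infty)$, and the equation has at most one solution there.

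Consequently $K^b$ does not have two independent eigenvectors with
eigenvalues in $(1,\infty)$, and neither does $K$.
Proposition~\ref{tree:reduction} gives $\lambda_1(X)\ge1/4-7\delta$. It
remains only to require $C_0\ge7C_1$.
\end{proof}

\subsection{Sharpness of the rate and of the graph condition}

The next proposition proves \eqref{intro:upper} and so completes the
proof of Theorem~\ref{thm:main}.

\begin{proposition}[Regions with small twists]\label{sharp:rate}
Fix $\ell\ge\ell_0$, and consider finite connected $r$-tangle-free cubic
graphs with $r\to\infty$. For uniform twists,
$\lambda_1(X)\le1/4-ce^{-\ell/4}$ with probability tending to one.
\end{proposition}

\begin{proof}
Let $\Omega\subset\mathbb H$ be the convex domain tiled by reflecting one
hexagon of $P$ repeatedly in its long sides. The infinite tree of pants
$X_0$ with all twists zero is the double of $\Omega$. The
orientation-preserving subgroup of the reflection group uniformizes a
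complete pair of pants $Y'$ with cuffs of length $2w$, and acts
cocompactly on $\Omega$. The growth exponent of $X_0$ is therefore at most
the critical exponent $\alpha_0$ of this subgroup.

The spectrum of $Y'$ is bounded below by $cw$. This is a case of the
estimates in \cite{DPRS}; we include the argument. The surface $Y'$ is
covered by three cylindrical ends and a compact piece $Y'_0$ overlapping
them, whose geometry stays bounded as $w\to0$. Each end has metric
$dt^2+4w^2\cosh^2t\,d\vartheta^2$, with $\vartheta\in\R/\Z$. Let
$u\in C_c^\infty(Y')$. By Cauchy--Schwarz, the squared mean of $u$ on any
circle of an end is at most
\[
 \|\nabla u\|_2^2\int_\R\frac{dt}{2w\cosh t}=\frac\pi{2w}\|\nabla u\|_2^2.
\]
The Poincar\'e and trace inequalities on $Y'_0$ give
$\int_{Y'_0}u^2\le Cw^{-1}\|\nabla u\|_2^2$. Cut off $u$ in the overlaps and
use the spectral bound $1/4$ for the cylinder. This gives the same
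estimate on the ends, as required.

If $\alpha_0>1/2$, the bottom of the spectrum of $Y'$ equals
$\alpha_0(1-\alpha_0)$ \cite{Patterson}. In all cases, therefore,
$\alpha_0\le1-cw$. By Brooks' inequality, some $u\in C_c^\infty(X_0)$ has
Rayleigh quotient strictly below $1/4-cw$, after decreasing $c$. Its
support lies over a ball of some radius $R$ in the tree. By continuity,
the same strict bound is attained when all twists in that ball are at
most some $t_0>0$ in absolute value. Both $R$ and $t_0$ depend only on
$\ell$.

By Lemma~\ref{mom:graphs}, $G$ contains a number of disjoint cycle-free
balls of radius $R+1$ that tends to infinity. With probability tending to
one, two of them have all twists in $[-t_0,t_0]$. This gives two test
functions with disjoint supports, and the min--max principle and
\eqref{pants:seam} finish the proof.
\end{proof}

\begin{proposition}[Weak expanders]\label{sharp:graph}
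Let $\ell\ge\ell_0$, and let $G$ be a finite cubic graph of girth greater
than $3e^\ell$. For uniform twists,
\[
 \E\min\{\lambda_1(X),1\}\le C\ell(3-\theta_2).
\]
\end{proposition}

\begin{proof}
Put $\kappa=3-\theta_2$. Take an adjacency eigenfunction for $\theta_2$
with mean zero and mean square one, and regard it as a function $u$ on
$X$ that is constant on each pair of pants. Let $x,y$ be the endpoints of
a Liouville-random geodesic segment of length one. The multiplier of the
average over circles of radius one, at an eigenvalue $\lambda_i$, is at
most $1-c\min\{\lambda_i,1\}$. Hence
\[
 c\,\E\min\{\lambda_1,1\}\le\tfrac12\E|u(x)-u(y)|^2.
\]

The segment crosses at most $e^\ell$ cuffs, so it stays over a cycle-free
ball of $G$. By Crofton's formula it crosses $3\ell/(2\pi^2)$ cuffs on
average. Every permutation of the cuffs of $P$ is induced by an
orientation-preserving isometry, and the twists are uniform. Thus, given
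that the pants containing $x$ and $y$ are at graph distance $j$, they form
a uniform pair at that distance.

Let $\varphi_j\in[-1,1]$ be the correlation of the eigenfunction over such
pairs. Then $\varphi_0=1$, $\varphi_1=1-\kappa/3$, and
\[
 2(\varphi_j-\varphi_{j+1})=(\varphi_{j-1}-\varphi_j)+\kappa\varphi_j.
\]
Induction gives $|\varphi_j-\varphi_{j+1}|\le\kappa$, so
$1-\varphi_j\le j\kappa$. Since $j$ is at most the number of crossings,
$\frac12\E|u(x)-u(y)|^2\le3\ell\kappa/(2\pi^2)$.
\end{proof}

\end{document}
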